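\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\ev}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{Growth of lattice Hastings-Levitov in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the solvable structure of the Hastings-Levitov$(0)$ model is present in an aggregation model with identical particles on $\BZ^d$. The model is dielectric breakdown with exponent $\eta=-1$: a site joins the aggregate through each boundary edge at a rate equal to the reciprocal of the harmonic measure it would receive. We prove that in every dimension $d\ge2$ the aggregate is a Euclidean ball up to a polylogarithmic error. The mean arrival time of each site is exactly the potential kernel, and the harmonic measure of each tree is a martingale. For planar growth from a long fiber we prove that the height and the size of a tree have tail exponents $1/2$ and $1/3$, and that a tree with $n$ particles has height $n^{2/3}$ up to logarithmic factors. This is the law that Meakin predicted for DLA and that Berger, Procaccia and Turner obtained for stationary Hastings-Levitov$(0)$.
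\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1984 Niemeyer, Pietronero and Wiesmann \cite{NPW} introduced the dielectric breakdown model, in which a lattice aggregate grows at a rate proportional to the $\eta$-th power of harmonic measure. The value $\eta=0$ gives the Eden model and $\eta=1$ gives diffusion limited aggregation (DLA). Hastings and Levitov \cite{HL} later proposed the planar models HL$(\alpha)$, built by composing conformal maps. A comparison of local growth speeds matches HL$(\alpha)$ with $\eta=\alpha-1$.

The best understood member of either family is HL$(0)$. Its small-particle limit is a disk, its harmonic measure flow converges to the Brownian web \cite{NT}, and its fluctuations are Gaussian \cite{Sil}. These results rest on the fact that HL$(0)$ is a composition of independent conformal maps. This has two costs: the model exists only in the plane, and each particle is distorted by all the earlier maps.

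In 1983 Meakin \cite{Mea} simulated DLA on a long fiber and predicted that a tree with $n$ particles has height $n^{2/3}$. Berger, Procaccia and Turner \cite{BPT} constructed a stationary version SHL$(0)$ of HL$(0)$ on the half-plane. They showed that its particle sizes are tight, that the harmonic measure of a tree is a martingale, and that Meakin's law holds. In \cite[Question 2]{BPT} they asked how far their scaling picture extends, above all to aggregates of identical particles. Logarithmic fluctuations of SHL$(0)$ were then proved in \cite{BP}, and the full Brownian web limit in \cite{CLPZ}. The latter paper also announces related work of Elboim, Procaccia and Yadin on stretched internal DLA.

Much less is known on the lattice. For $\eta>0$ there are upper bounds on the radius, due to Kesten \cite{KesArms} for DLA and to Losev and Smirnov \cite{LS} more generally. Dembo and Junge \cite{DJ} recently showed that DLA does not fill a ball. The Eden model has a limit shape, which is not known explicitly and is not a ball in high dimensions \cite{KesFPP}. The Euclidean ball does arise for internal DLA \cite{LBG}, with logarithmic errors \cite{AG,JLS,JLS2}, but that model is driven from inside the aggregate. We know of no lattice dielectric breakdown model whose limit shape or tree exponents have been identified.

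In this paper we identify both, for $\eta=-1$. The rule is that an edge from the aggregate $A$ to a vacant site $x$ attaches $x$ at rate
\[
\frac1{H_{A\cup\{x\}}(x)},
\]
where $H$ is harmonic measure from infinity. In electrical terms, every boundary edge supplies unit current, and a site needs on average the time required to collect its equilibrium charge. We show that with this rule the two martingales behind HL$(0)$ hold exactly, with no conformal maps and in any dimension. For this reason we call the process \emph{lattice Hastings-Levitov}.

The results have three limitations. First, they do not concern DLA, and Meakin's prediction for $\eta=1$ remains open. They show that the exponent found in \cite{BPT} survives the passage to identical particles at $\eta=-1$. Second, we determine the tree exponents but do not prove a Brownian scaling limit. Third, the convention in the rule matters. The rule of \cite{NPW} uses the potential at $x$ in place of $H_{A\cup\{x\}}(x)$. The two differ by a factor between $1$ and $2d$, and the exact identities hold for the convention used here.

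\subsection{Overview of results}

Section \ref{sec:def} defines the process on $\BZ^d$ and on a cylinder, which models a fiber of length $L$ with periodic boundary conditions. Section \ref{sec:mart} proves the exact identities (Theorem \ref{thm:mart}): in the mean, the potential falls at unit speed at every vacant site, and the harmonic measure of each tree is conserved. Section \ref{sec:height} deduces that the aggregate on the cylinder is flat up to an error $C\log^2L$.

The main result, Theorem \ref{thm:ball}, is in Section \ref{sec:ball}. For every $d\ge2$, almost surely the aggregate grown from one site eventually satisfies
\[
B(\rho-C\log^\gamma\rho)\subset A\subset B(\rho+C\log^\gamma\rho),
\]
where $\rho$ is the radius of the Euclidean ball of volume $|A|$. Here $\gamma=2$ in the plane and $\gamma\le5$ in general.

Section \ref{sec:trees} treats the tree $\CT$ growing from one site of the fiber. Theorem \ref{thm:trees} shows that for $n\le L$, up to powers of $\log L$,
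\[
\prob(\CT\text{ has height at least }n)\approx n^{-1/2},\qquad \prob(|\CT|\ge n)\approx n^{-1/3},
\]
and that a tree conditioned on $|\CT|\ge n$ has height $\approx n^{2/3}$.

Several ideas come from earlier work. The one-step formulas of Lemma \ref{lem:had} are discrete versions of Hadamard's variational formula; see \cite{HMP}, and \cite{LS} for the capacity increment. Controlling a martingale by the decrease of the Green function is familiar from the Gaussian free field \cite{HN}. The harmonic explorer \cite{SS} is an earlier growth rule under which a harmonic function is a martingale. The bootstrap of Section \ref{sec:ball}, with its separate treatment of thin tentacles, is modeled on \cite{JLS,JLS2}. Reading the size of a tree from its harmonic measure follows \cite{BPT}.

\subsection{Open problems and questions}

\begin{question}
Do the trees on the cylinder converge to the Brownian web? Do the fluctuations of the arrival times converge to a Gaussian field? The martingales are available in both cases. What is missing is a law of large numbers for their quadratic variations.
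\end{question}

\begin{question}
What is the true order of the error in Theorem \ref{thm:ball}? Can the logarithms in Theorem \ref{thm:trees} be removed, so that it holds on the infinite line?
\end{question}

\begin{question}
For growth from a hyperplane in $\BZ^d$ with $d\ge3$, the analogy with the voter model suggests that a tree with $n$ particles has height $n^{1/2+o(1)}$. Is this so?
\end{question}

\section{Definition of the process}\label{sec:def}

We work in two geometries. The first is $\BZ^d$, $d\ge2$, with seed $A_0=\{0\}$. The second is the \emph{cylinder} $(\BZ/L\BZ)\times\{0,1,2,\dots\}$, whose seed $A_0$ is the bottom row. On the cylinder $d=2$, $L$ is large, and $y(z)$ is the height of $z$. We write $B(z,r)$ for the set of sites within Euclidean distance $r$ of $z$, and $B(r)=B(0,r)$. Constants $c,C$ depend only on $d$ and may change from line to line.

An \emph{aggregate} is a finite connected set $A\supset A_0$. Sites outside $A$ are \emph{vacant}, and a finite component of vacant sites is a \emph{hole}. Let $\partial A$ be the set of edges $(a,x)$ with $a\in A$ and $x\notin A$. We call such an $x$ a \emph{boundary site}.

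Let $H_A$ be the harmonic measure of $A$. It is the limiting hitting distribution of simple random walk from far away, conditioned to hit $A$ if $d\ge3$. We give it total mass $1$ on $\BZ^d$ and $L$ on the cylinder, and call $H_A(a)$ the \emph{charge} of $a$. For $x\notin A$ put
\[
q_A(x)=H_{A\cup\{x\}}(x).
\]

\begin{definition}
The \emph{lattice Hastings-Levitov process} is the Markov jump process $(A_t)$, started from $A_0$, in which each edge $(a,x)\in\partial A_t$ fires at rate $1/q_{A_t}(x)$. When it fires, $x$ is added and $a$ becomes its \emph{parent}. Sites of a hole have $q=0$. Accordingly a hole is filled as soon as it forms, one site at a time, each time through a uniformly chosen boundary edge of the hole.
\end{definition}

Let $T(z)$ be the time at which $z$ is added. The \emph{tree} of a site consists of that site and its descendants. The jump times may accumulate, but the jump chain is defined for all steps, and the word ``eventually'' refers to this chain. Martingales will always be stopped before the aggregate exceeds some fixed size.

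\subsection{Potential theory}

We recall standard facts from \cite[Chapters 4 and 6]{LL}. Let $\Delta f(z)=\sum_{w\sim z}(f(w)-f(z))$. On $\BZ^d$ let $\varphi$ be the potential kernel, normalized by $\Delta\varphi=\delta_0$ and $\varphi(0)=0$. For $d\ge3$ it is a constant minus the Green function. On the cylinder let $\varphi=y$.

The \emph{potential} $u_A$ is the function that vanishes on $A$, satisfies $\Delta u_A=H_A$, and differs from $\varphi$ by a bounded amount. It is positive at vacant sites outside holes, and $H_A(a)=\sum_{x\sim a}u_A(x)$ for $a\in A$. On $\BZ^d$,
\begin{equation}\label{eq:b}
u_A(z)=\sum_aH_A(a)\varphi(z-a)-b_A,\qquad b_A=\sum_aH_A(a)\varphi(a).
\end{equation}
For $d\ge3$ we have $u_A(\infty)=\varphi(\infty)-b_A=1/\capa(A)$, where $\capa$ is the capacity, and $u_A(z)/u_A(\infty)$ is the probability that the walk from $z$ never hits $A$.

Call $f$ \emph{regular off $A$} if it is bounded, harmonic outside $A$, and $\sum_z\Delta f(z)=0$. Such a function has a limit $f(\infty)$, which is its $H_A$-average. It satisfies
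\[
f(x)=\sum_aP_A(x,a)f(a).
\]
Here $P_A(x,\cdot)$ is the hitting distribution of $A$ from $x$, with the mass of the walks that never hit $A$ distributed according to $H_A$. In particular $f$ is determined by its values on $A$ and obeys the maximum principle.

Let $G_A(z,x)$ be $1/2d$ times the expected number of visits to $x$ by the walk from $z$ before it hits $A$. Put
\[
g_A=G_A\quad(d=2),\qquad g_A(z,x)=G_A(z,x)+\frac{u_A(z)u_A(x)}{u_A(\infty)}\quad(d\ge3).
\]
The kernel $g_A$ is nonnegative, symmetric and positive semidefinite. For $x\notin A$, the function $g_A(\cdot,x)$ is the unique function that is regular off $A\cup\{x\}$, vanishes on $A$, and has Laplacian $-1$ at $x$. Its Laplacian at $a\in A$ is $P_A(x,a)$. On $\BZ^d$ its limit at infinity is $u_A(x)$.

We abbreviate $u_t=u_{A_t}$, and similarly for $g_t$, $b_t$, $H_t$ and $q_t$. Thus $u_0=\varphi$ and $b_0=0$.

\begin{lemma}\label{lem:std}
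The following estimates hold.
\begin{itemize}
\item[(i)] On $\BZ^d$, $\varphi(z)=F(|z|)+O(|z|^{-d})$, where $F'(r)=c_dr^{1-d}$ and $c_d>0$. If $d\ge3$, then $G_A(z,x)\le C(1+|z-x|)^{2-d}$ and $|A|\le C\capa(A)^{d/(d-2)}$. On $\BZ^2$, $g_0(z,z)\le C\log(2+|z|)$. On the cylinder, $g_0(z,z)\le C\log L$ when $y(z)\le4L$.
\item[(ii)] Let $A\subset\BZ^2$ be connected with diameter at least $m$. The walk from a boundary site $x$ leaves $B(x,m)$ before hitting $A$ with probability at most $Cm^{-1/2}$. If $A$ is finite, then $H_A\le Cm^{-1/2}$.
\item[(iii)] If $m\ge1$ and $f\ge0$ is harmonic on $\{z:|z-w|<m\}$, then $f\ge cf(w)/m$ on that set.
\item[(iv)] If $f\ge0$ is regular off $B(m)\subset\BZ^d$, $m\ge1$, then $|f(z)-f(\infty)|\le Cf(\infty)(m/|z|)^{d-1}$ for $|z|\ge4m$.
\end{itemize}
\end{lemma}

References and proofs are in Appendix \ref{app:std}.

\section{Martingales}\label{sec:mart}

We begin with the effect of adding one site.

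\begin{lemma}\label{lem:had}
Let $x\notin A$ and $A'=A\cup\{x\}$. Then
\begin{align}
u_{A'}&=u_A-q_A(x)\,g_A(\cdot,x),\qquad q_A(x)=u_A(x)/g_A(x,x),\label{eq:du}\\
g_{A'}(z,w)&=g_A(z,w)-g_A(z,x)g_A(x,w)/g_A(x,x).\label{eq:dg}
\end{align}
On $\BZ^d$ we also have $b_{A'}=b_A+q_A(x)u_A(x)$. For every $z\notin A$,
\begin{equation}\label{eq:one}
\sum_{(a,x)\in\partial A}g_A(z,x)=1.
\end{equation}
If $x$ is a boundary site, then $g_A(\cdot,x)\le1$ and $u_A(x)\le q_A(x)\le2d\,u_A(x)$.
\end{lemma}

\begin{proof}
The function $u_A-u_{A'}$ is regular off $A'$, vanishes on $A$, and has Laplacian $-q_A(x)$ at $x$. It therefore equals $q_A(x)g_A(\cdot,x)$. Evaluating at $x$ gives the formula for $q_A(x)$, and evaluating at infinity gives the formula for $b_{A'}$. As a function of $z$, the right side of \eqref{eq:dg} has the properties that characterize the left side.

By symmetry, the sum in \eqref{eq:one} is $\sum_{a\in A}\Delta g_A(\cdot,z)(a)=\sum_aP_A(z,a)=1$. For a boundary site $x$, taking $z=x$ in \eqref{eq:one} gives $g_A(x,x)\le1$. The maximum principle gives $g_A(\cdot,x)\le g_A(x,x)$. Finally $1=-\Delta g_A(\cdot,x)(x)\le2d\,g_A(x,x)$.
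\end{proof}

Thus $u_t$, $g_t$ and the charge of any occupied site decrease in time. Filling a hole changes neither the potential nor the charges.

\begin{theorem}\label{thm:mart}
The following processes, stopped when the aggregate exceeds any fixed size, are martingales.
\begin{itemize}
\item[(i)] $M_t(z)=u_t(z)+t\wedge T(z)-\varphi(z)$, for every site $z$.
\item[(ii)] $b_t-t$, on $\BZ^d$.
\item[(iii)] The total charge $Y_t=H_t(\CT_t)$ of the tree $\CT_t$ of a given site, from the time that site is added.
\end{itemize}
In {\rm(iii)}, let $h_t(x)=P_{A_t}(x,\CT_t)$. When $(a,x)$ fires, $Y$ jumps by $q_{t-}(x)(\ind_{\CT_{t-}}(a)-h_{t-}(x))$.
\end{theorem}

\begin{proof}
When $(a,x)$ fires, $u(z)$ falls by $q(x)g(z,x)$. The rate of this event is $1/q(x)$. By \eqref{eq:one}, the drift of $u(z)$ is $-1$ as long as $z$ is vacant. This proves (i). In the same way, the drift of $b$ is $\sum_{(a,x)}u(x)=\sum_aH(a)=1$.

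Apply $\Delta$ to \eqref{eq:du}. When $x$ is added, each old site $a'$ loses charge $q(x)P_A(x,a')$, while $x$ receives charge $q(x)$. This gives the formula for the jump of $Y$. Since $h=\ind_{\CT}$ on $A$, the drift of $Y$ is
\[
\sum_{(a,x)\in\partial A}\bigl(h(a)-h(x)\bigr)=-\sum_{a\in A}\Delta h(a).
\]
The right side is zero because $h$ is regular off $A$.
\end{proof}

We use a standard exponential inequality, in the spirit of \cite{Fre}. Let $N$ be a compensated jump martingale with $N_0=0$. Suppose its jumps are bounded by $J$ and the sum of their squares is at most $V$. Then
\begin{equation}\label{eq:exp}
\prob\Bigl(\sup_t|N_t|\ge\xi\Bigr)\le2\exp(-\theta\xi+\theta^2V),\qquad0<\theta\le\frac1{2J}.
\end{equation}
Indeed, the stochastic exponential of $\pm\theta N$ is a positive local martingale. It is at least $\exp(\pm\theta N_t-\theta^2V)$, because $\log(1+v)\ge v-v^2$ for $|v|\le1/2$.

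For a finite set $Q$, write $f(Q)$ for the average of $f$ over $Q$, and similarly for kernels. The next lemma needs no information on the shape of the aggregate beyond a bound on charges.

\begin{lemma}\label{lem:conc}
Let $\sigma\le\tau$ be stopping times, and suppose that $q_t\le K$ at all boundary sites for $\sigma\le t<\tau$.
\begin{itemize}
\item[(i)] For every site $z$ and $\xi>0$,
\[
\prob\Bigl(\sup_{\sigma\le t\le\tau}|M_t(z)-M_\sigma(z)|\ge\xi\Bigr)\le2\exp\Bigl(-\frac{\xi}{2K}+\frac{g_0(z,z)}4\Bigr).
\]
\item[(ii)] Let $d\ge3$, let $Q$ be a cube of side $s$, and suppose $u_\sigma(\infty)\le s^{2-d}$. For $0<\eps\le1$,
\[
\prob\Bigl(\sup_{\sigma\le t\le\tau}|M_t(Q)-M_\sigma(Q)|\ge\eps K\Bigr)\le2\exp(-c\eps^2s^{d-2}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
When $x$ is added, $M(Q)$ jumps by $-q(x)g(Q,x)$. By \eqref{eq:dg} and $g(x,x)\le1$, the quantity $g(Q,Q)\ge0$ falls by at least $g(Q,x)^2$ at that moment. So the squares of the jumps sum to at most $K^2g_\sigma(Q,Q)$.

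For (i), take $Q=\{z\}$ and apply \eqref{eq:exp} with $J=K$ and $\theta=1/(2K)$. For (ii), Lemma \ref{lem:std}(i) gives $g_\sigma(Q,x)\le Cs^{2-d}+u_\sigma(\infty)\le Cs^{2-d}$ for all $x$. Apply \eqref{eq:exp} with $J=CKs^{2-d}$, $V=CK^2s^{2-d}$ and $\theta=c\eps s^{d-2}/K$.
\end{proof}

\section{Typical height on the cylinder}\label{sec:height}

The simplest use of these martingales is to show that the interface on the cylinder moves at unit speed and stays flat.

\begin{theorem}\label{thm:flat}
There is a constant $C_0$ such that the following holds with $\ell=C_0\log^2L$ and $L$ large. With probability at least $1-L^{-20}$, for all $t\le2L$,
\begin{equation}\label{eq:flat}
\{y\le t-\ell\}\subset A_t\subset\{y\le t+\ell\}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\tau$ be the minimum of $2L$ and the first time at which \eqref{eq:flat} fails. For $t<\tau$, comparison with flat aggregates gives
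\begin{equation}\label{eq:ubound}
y-t-\ell\le u_t\le(y-t+\ell+1)_+.
\end{equation}
So $u_t\le C\ell$ within distance $\ell+1$ of any boundary site $x$. Lift the aggregate to $\BZ^2$ and apply Lemma \ref{lem:std}(ii). This gives
\begin{equation}\label{eq:qcyl}
u_t(x)\le q_t(x)\le C\sqrt\ell.
\end{equation}
By Lemmas \ref{lem:conc}(i) and \ref{lem:std}(i), each $z$ with $y(z)\le4L$ satisfies
\[
\prob\Bigl(\sup_{t\le\tau}|M_t(z)|\ge\ell\Bigr)\le2\exp(-c\sqrt\ell+C\log L).
\]
This is at most $L^{-30}$ if $C_0$ is large.

Suppose \eqref{eq:flat} fails at time $\tau$. One possibility is a site $z\in A_\tau$ with $\tau+\ell<y(z)\le4L$, and then $M_\tau(z)=T(z)-y(z)<-\ell$. The other is a vacant site $z$ with $y(z)\le\tau-\ell$, and then $M_\tau(z)\ge\tau-y(z)\ge\ell$. A union bound over $z$ finishes the proof.
\end{proof}

\section{The aggregate is a Euclidean ball}\label{sec:ball}

In this section the process lives on $\BZ^d$. Set $\gamma=2$ for $d=2$, and $\gamma=\max\{2,\frac{d+2}{d-2}\}$ for $d\ge3$.

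\begin{theorem}\label{thm:ball}
Let $d\ge2$, and let $\rho_t$ be the radius of the Euclidean ball of volume $|A_t|$. There is a constant $C=C(d)$ such that almost surely, eventually,
\[
B(\rho_t-C\log^\gamma\rho_t)\subset A_t\subset B(\rho_t+C\log^\gamma\rho_t).
\]
\end{theorem}

\begin{corollary}
For every $z\in\BZ^d$ we have $\ev\,T(z)=\varphi(z)$.
\end{corollary}

\begin{proof}
Let $\tau_n$ be the first time at which $|A_t|\ge n$. Optional stopping gives $\ev[T(z)\wedge\tau_n]=\varphi(z)-\ev\,u_{\tau_n}(z)$. We have $0\le u_{\tau_n}(z)\le\varphi(z)$, and by Theorem \ref{thm:ball} $z$ is eventually added. Let $n\to\infty$.
\end{proof}

Define the outer radius, the inner radius and the width by
\[
R_t=\max_{a\in A_t}|a|,\qquad R^-_t=\min_{x\notin A_t}|x|,\qquad W_t=R_t-R^-_t.
\]
The outer radius grows by at most $1$ at each jump.

\subsection{Thin tentacles}

In the plane, Beurling's estimate makes the jumps of $M(z)$ small. For $d\ge3$ we control only averages over cubes, and these do not detect a thin tentacle. However, a tentacle that runs through a region of high potential must contain sites of large charge, and such sites are slow to attach.

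\begin{lemma}\label{lem:tent}
Let $\sigma$ be a stopping time and $z$ a site. Let $\lambda,\theta>0$, $s\ge1$ and $D\ge Cs^{d+2}(1+\theta/\lambda)$. With probability at least $1-e^{-cD/s}$, there is no $t\in[\sigma,\sigma+\theta]$ for which all of the following hold:
\begin{itemize}
\item $A_\sigma\cap B(z,D)=\emptyset$ and $z\in A_t$;
\item every site of $B(z,D)$ is within distance $s$ of a site where $u_t\ge\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose there is such a $t$. Let $A$ be any state of the process up to time $t$, and let $w\in A\cap B(z,D)$. There is a site $w'$ within distance $s$ of $w$ with $u_A(w')\ge\lambda$. Let $a$ be a site of $A$ nearest to $w'$, so that $|a-w'|\le s$. It has a neighbor $x$ strictly closer to $w'$. By Lemma \ref{lem:std}(iii),
\[
H_A(a)\ge u_A(x)\ge c\lambda/s,\qquad\text{and}\qquad|a-w|\le2s.
\]
Charges decrease in time. So if $a\in B(z,D)$, then $a$ was added after $\sigma$ by a firing with $q\ge c\lambda/s$. Call such a firing \emph{heavy}. Heavy firings at a given site occur at rate at most $Cs/\lambda$.

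Apply this with $A=A_t$ and $w=z$, and call the resulting site $a_1$. Apply it again with $A=A_{T(a_1)-}$ and $w$ the parent of $a_1$, and continue. We obtain $k=\lfloor D/3s\rfloor$ heavy firings, at sites $a_1,\dots,a_k$ and at strictly decreasing times in $(\sigma,\sigma+\theta]$. They satisfy $|a_1-z|\le3s$ and $|a_{i+1}-a_i|\le3s$. The expected number of such chains is at most
\[
(Cs^d)^k\,\frac{(Cs\theta/\lambda)^k}{k!}\le\Bigl(\frac{Cs^{d+2}\theta}{\lambda D}\Bigr)^k\le e^{-k}.\qedhere
\]
\end{proof}

Our first application compares the capacity with the outer radius.

\begin{lemma}\label{lem:apriori}
For $d\ge3$ there is a constant $C_1$ such that almost surely, eventually, $u_t(\infty)\le C_1R_t^{2-d}$.
\end{lemma}

\begin{proof}
The capacity tends to infinity along the jump chain, and its jumps are bounded. For large $k$ put $U=2^{-k}$ and $\rho=U^{-1/(d-2)}$. Let $\sigma$ and $\sigma'$ be the first times at which $u_t(\infty)\le U$ and $u_t(\infty)\le U/2$. Then $u_\sigma(\infty)\ge0.99U$, $b_{\sigma'}-b_\sigma\le0.51U$ and $|A_{\sigma'}|\le C\rho^d$. We claim that
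\begin{equation}\label{eq:epoch}
\prob(R_{\sigma'}>R_\sigma+C\rho)\le CU.
\end{equation}

After $\sigma$ we have $q\le2dU$. So the jumps of $b$ are at most $CU^2$, and up to time $\sigma'$ their squares sum to at most $CU^3$. By Theorem \ref{thm:mart}(ii) and Chebyshev's inequality, $\sigma'-\sigma\le0.6U$ with probability at least $1-CU$.

By \eqref{eq:b} there is a constant $C'$ such that $u_\sigma\ge0.9U$ at distance at least $C'\rho$ from $A_\sigma$. Let $Z$ be the set of sites whose distance from $A_\sigma$ lies in $[(C'+2)\rho,(C'+2)\rho+1]$. It has at most $C\rho^{2d}$ elements. Take $s=\lfloor\rho^{1/(2d+4)}\rfloor$ and apply Lemma \ref{lem:conc}(ii) to all cubes $Q$ of side $s$ within distance $2\rho$ of $Z$. With probability at least $1-CU$, all of them satisfy
\[
u_{\sigma'}(Q)\ge u_\sigma(Q)-(\sigma'-\sigma)-0.1U\ge0.2U.
\]
Now use Lemma \ref{lem:tent} for each $z\in Z$, with $\lambda=0.2U$, $\theta=0.6U$, $D=\rho$, and $s\sqrt d$ in place of $s$. With probability at least $1-CU$, the set $A_{\sigma'}$ misses $Z$. Since $A_{\sigma'}$ is connected, \eqref{eq:epoch} follows.

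By Borel-Cantelli, $R_{\sigma'}\le R_\sigma+C\rho$ for all large $k$. The numbers $\rho$ grow geometrically in $k$, so summing over $k$ proves the lemma.
\end{proof}

\subsection{Improving a bound on the width}

\begin{proposition}\label{prop:boot}
There is a constant $C_2$ with the following property. Let $r$ be large and $C_2\log^\gamma r\le\ell\le2r$. Let $\tau$ be the first time at which
\begin{itemize}
\item $W_t>\ell$, or
\item $R_t\ge2r$, or
\item $d\ge3$, $R_t\ge\log r$ and $u_t(\infty)>C_1R_t^{2-d}$.
\end{itemize}
With probability at least $1-r^{-3}$, every $t\le\tau$ with $r\le R_t<2r$ satisfies $W_t\le\ell/2$.
\end{proposition}

\begin{proof}
Put $\lambda=\ell r^{1-d}$. This is the order of the change in $\varphi$ over a radial distance $\ell$ at radius $r$. We fix a small $\eps>0$ at the end and take $C_2$ large in terms of $\eps$. The constants $c,C$ depend on neither. We say that an event holds \emph{with high probability} if it fails with probability at most $r^{-4}$. Let
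\[
\CR=\{z:r/4\le|z|\le4r\}.
\]

\smallskip
\emph{Step 1: charges.} Let $t<\tau$ and $R=R_t\ge\log r$, and put $m=\min(\ell,R)$. We claim that every boundary site satisfies
\begin{equation}\label{eq:q}
q_t(x)\le Cm^\beta R^{1-d},\qquad\text{where }\beta=\tfrac12\text{ for }d=2\text{ and }\beta=1\text{ for }d\ge3.
\end{equation}
If $R<4\ell$, this follows from Lemma \ref{lem:std}(ii) for $d=2$, and from $q\le2d\,u_t(\infty)$ for $d\ge3$.

Let $R\ge4\ell$. The function $u_t-\varphi$ is regular off $A_t$, and every site of $A_t$ with a vacant neighbor has norm at least $R-\ell-1$. By the maximum principle and Lemma \ref{lem:std}(i), $u_t\le C\ell R^{1-d}$ on $B(R+2\ell)$. This proves \eqref{eq:q} for $d\ge3$. For $d=2$, Lemma \ref{lem:std}(ii) gives a further factor $C\ell^{-1/2}$.

\smallskip
\emph{Step 2: the effect of early growth.} Let $\sigma$ be the first time at which $R_t\ge r/20$. For $z\in\CR$ and $t\le\sigma\wedge\tau$, the process
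\[
X_t(z)=u_t(z)+b_t-\varphi(z)=\sum_aH_t(a)\bigl(\varphi(z-a)-\varphi(z)\bigr)
\]
is a martingale, by Theorem \ref{thm:mart}. Until $R_t$ first reaches $\log r$, and at that time, the last expression is at most $Cr^{1-d}\log r\le\eps\lambda/2$ in absolute value.

Consider a later step, which adds $x$ to an aggregate of outer radius $R$. The increment of $b$ is $\delta b=q(x)u(x)\le Cm^{2\beta}R^{2-2d}$. By \eqref{eq:du} and Lemma \ref{lem:std}(iv), the jump of $X(z)$ has size
\[
q(x)\,|g(z,x)-g(\infty,x)|\le C(R/r)^{d-1}\,\delta b.
\]
This is at most $Cr^{1-d}$, since $m^{2\beta}\le R^{d-1}$. Its square is at most $Cr^{2-2d}m^{2\beta}\,\delta b$.

For $d=2$ we have $m^{2\beta}\le\ell$ and $\sum\delta b\le C\log r$. For $d\ge3$, consider the steps with $R\in[2^j,2^{j+1})$. For these $m^2\le2^{j+1}\ell$, and $\sum\delta b$ is at most the value of $u(\infty)$ before the first of them, hence at most $C_12^{-j}$. In all dimensions, then, the squares of the jumps sum to at most $Cr^{2-2d}\ell\log r$.

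Apply \eqref{eq:exp} with $\theta=cr^{d-1}/\sqrt\ell$. The probability of a deviation $\eps\lambda/2$ is at most $2\exp(-c\eps\sqrt\ell+C\log r)$. Since $\ell\ge C_2\log^2r$, with high probability $|X_{\sigma\wedge\tau}|\le\eps\lambda$ on all of $\CR$.

There is nothing to prove if $\tau\le\sigma$, so assume $\sigma<\tau$. From now on we shift the origin of time so that $\sigma=b_\sigma$. Then for $z\in\CR$ and $\sigma\le t\le\tau$,
\begin{equation}\label{eq:E}
u_t(z)+t\wedge T(z)=\varphi(z)+E_t(z),
\end{equation}
where $E_t(z)$ is $X_\sigma(z)$ plus the increment of $M(z)$ over $[\sigma,t]$.

In Steps 3 to 5 we show that, with high probability, for all $t\in[\sigma,\tau]$:
\begin{align}
z\in A_t,\quad r/3\le|z|\le3r\quad&\Longrightarrow\quad\varphi(z)\le t+4\eps\lambda,\label{eq:out}\\
z\notin A_t,\quad r/2\le|z|\le2r+1\quad&\Longrightarrow\quad\varphi(z)\ge t-17\eps\lambda.\label{eq:in}
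\end{align}

\smallskip
\emph{Step 3: the plane.} For $d=2$ we have $q\le C\sqrt\ell/r$ on $[\sigma,\tau)$. By Lemma \ref{lem:conc}(i), with high probability $|E_t|\le2\eps\lambda$ on $\CR$ for all $t\in[\sigma,\tau]$. Both \eqref{eq:out} and \eqref{eq:in} now follow from \eqref{eq:E}.

\smallskip
\emph{Step 4: the outer bound for $d\ge3$.} Now $q\le C\lambda$ on $[\sigma,\tau)$. Let $s=\lceil(C_3\log r)^{1/(d-2)}\rceil$, with $C_3$ large in terms of $\eps$. Below, ``cube'' means a cube of side $s$. By Lemma \ref{lem:conc}(ii), with high probability
\begin{equation}\label{eq:EQ}
|E_t(Q)|\le2\eps\lambda\qquad\text{for all cubes }Q\subset\CR\text{ and all }t\in[\sigma,\tau].
\end{equation}
Let $D=c\eps\ell$, with $c$ so small that $\varphi$ varies by at most $\eps\lambda$ on $B(z,2D)\subset\CR$ whenever $r/3\le|z|\le3r$. If $C_2$ is large, then $D/s^{d+2}$ is as large as we wish. This is where $\gamma\ge(d+2)/(d-2)$ is used.

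Fix such a $z$. We first check that, given \eqref{eq:EQ}, there is a constant $C_4$ such that
\begin{equation}\label{eq:notearly}
T(w)>\varphi(z)-C_4\lambda\qquad\text{for all }w\in A_\tau\cap B(z,D).
\end{equation}
If $\ell\ge r/100$, then $T(w)>\sigma=\varphi(\infty)-u_\sigma(\infty)\ge\varphi(z)-Cr^{2-d}$, which is enough. Otherwise, just before time $T(w)$ the outer radius is at least $|w|-1$ and the width is at most $\ell$. So some cube $Q\subset\CR\cap B(z,3\ell)$ is already full. For this cube, \eqref{eq:E} and \eqref{eq:EQ} give $T(w)\ge T(Q)\ge\varphi(Q)-2\eps\lambda\ge\varphi(z)-C\lambda$. This proves \eqref{eq:notearly}.

Suppose \eqref{eq:out} fails for $z$ at time $t$. By \eqref{eq:E} and \eqref{eq:EQ}, every cube $Q\subset B(z,2D)$ has
\[
u_t(Q)\ge\varphi(Q)-t-2\eps\lambda\ge\eps\lambda.
\]
Let $\sigma_z=\max\{\sigma,\varphi(z)-C_4\lambda\}$. By \eqref{eq:notearly}, the aggregate misses $B(z,D)$ at time $\sigma_z$, and $\sigma_z\le t\le\sigma_z+C_4\lambda$. Apply Lemma \ref{lem:tent} with level $\eps\lambda$, duration $C_4\lambda$, and $s\sqrt d$ in place of $s$. The probability of this situation is at most $e^{-cD/s}\le r^{-20d}$. A union bound over $z$ proves \eqref{eq:out}.

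\smallskip
\emph{Step 5: the inner bound for $d\ge3$.} Fix $z$ with $r/2\le|z|\le2r+1$, and put $t_1=\varphi(z)+16\eps\lambda$. By \eqref{eq:b}, $t_1\ge b_\sigma=\sigma$. Suppose that $t_1\le\tau$ and that \eqref{eq:out} and \eqref{eq:EQ} hold.

By \eqref{eq:out}, every $w\in B(z,2D)$ has $t_1\wedge T(w)\ge\varphi(z)-5\eps\lambda$. If $w$ is vacant at time $t_1$, then $t_1\wedge T(w)=\varphi(z)+16\eps\lambda$. On the other hand, by \eqref{eq:E} and \eqref{eq:EQ}, the average of $t_1\wedge T$ over any cube in $B(z,2D)$ is at most $\varphi(z)+3\eps\lambda$. So at least half of every such cube is occupied at time $t_1$.

By the local central limit theorem, a walk started anywhere in $B(z,D)$ hits $A_{t_1}$ before moving a distance $Cs$ with probability at least $c$. Iterating,
\[
u_{t_1}(z)\le u_{t_1}(\infty)\,Ce^{-cD/s}\le r^{-10d}.
\]
By Theorem \ref{thm:mart}(i), the conditional expectation of $(T(z)\wedge\tau-t_1)_+$ given the process up to time $t_1$ is at most $u_{t_1}(z)$. Hence the probability that $u_{t_1}(z)\le r^{-10d}$, $t_1+\eps\lambda\le\tau$ and $z$ is still vacant at time $t_1+\eps\lambda$ is at most $r^{-10d}/(\eps\lambda)$. A union bound over $z$ proves \eqref{eq:in}.

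\smallskip
\emph{Step 6: conclusion.} Let $t\le\tau$ and $r\le R_t<2r$. Choose $z\in A_t$ with $|z|=R_t$. If $R^-_t\ge r/2$, let $z'$ be a vacant site with $|z'|=R^-_t$. Otherwise, since there are no holes, we can choose a vacant $z'$ with $r/2\le|z'|\le r/2+1$.

By \eqref{eq:out} and \eqref{eq:in}, $\varphi(z)-\varphi(z')\le21\eps\lambda$. By Lemma \ref{lem:std}(i), $|z|-|z'|\le C\eps\ell$. Fix $\eps$ so that $C\eps\le1/8$. Since $\ell\le2r$, this rules out the second choice of $z'$. Therefore $W_t\le\ell/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
By Borel-Cantelli, almost surely the conclusion of Proposition \ref{prop:boot} holds for all large dyadic $r$ and all admissible integers $\ell$. By Lemma \ref{lem:apriori}, for large $r$ the third condition in the definition of $\tau$ never occurs.

Let $t$ be a late jump time. Choose a dyadic $r$ with $r\le R_t<2r$, and put
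\[
\ell=\Bigl\lceil\max\Bigl\{C_2\log^\gamma r,\ \sup_{t'<t}W_{t'}\Bigr\}\Bigr\rceil\le2r.
\]
Then $t\le\tau$, so $W_t\le\ell/2$. Thus, eventually, the width can set a new record only at a value below $C_2\log^\gamma R_t$. It follows that eventually $W_t\le C_2\log^\gamma R_t$. Since $R^-_t-\sqrt d\le\rho_t\le R_t+\sqrt d$, the theorem follows.
\end{proof}

\section{Number of particles in a tree}\label{sec:trees}

We return to the cylinder. Let $\CT_t$ be the tree of a fixed site of the bottom row. Let $\CT$ be the union of these sets along the whole jump chain, and let $\hgt(\CT)=\sup_{z\in\CT}y(z)$.

\begin{theorem}\label{thm:trees}
There is a constant $C$ such that the following holds for large $L$, with $\Lambda=(\log L)^C$. For $2\le n\le L$,
\begin{align}
\Lambda^{-1}n^{-1/2}&\le\prob\bigl(\hgt(\CT)\ge n\bigr)\le\Lambda n^{-1/2},\label{eq:t1}\\
\Lambda^{-1}n^{-1/3}&\le\prob\bigl(|\CT|\ge n\bigr)\le\Lambda n^{-1/3},\label{eq:t2}
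\end{align}
and
\begin{equation}\label{eq:t3}
\prob\Bigl(\Lambda^{-1}n^{2/3}\le\hgt(\CT)\le\Lambda n^{2/3}\ \Big|\ |\CT|\ge n\Bigr)\ge1-\frac1{\log L}.
\end{equation}
\end{theorem}

In particular, for any fixed $\delta>0$ and $L^\delta\le n\le L$, the three exponents are exact as $L\to\infty$.

Let $\ell$ and $\tau$ be as in Theorem \ref{thm:flat} and its proof. The charge $Y_t$ of $\CT_t$ is a martingale with $Y_0=1$. It is positive exactly when $\CT_t$ has a boundary edge, and once it vanishes the tree never grows again. By Theorem \ref{thm:mart}, its predictable quadratic variation grows at rate
\[
v_t=\sum_{(a,x)\in\partial A_t}q_t(x)\bigl(\ind_{\CT_t}(a)-h_t(x)\bigr)^2.
\]
The next lemma says that $Y$ is diffusive up to powers of $\ell$. It is a deterministic consequence of \eqref{eq:flat}, and is proved in Appendix \ref{app:var}.

\begin{lemma}\label{lem:var}
Let $t<\tau$. Then $v_t\le C\ell^3$. If $0<Y_t\le L^{2/3}$, then $v_t\ge L^{-3}Y_t$. If $L^{-3}\le Y_t\le L^{2/3}$, then $v_t\ge c\ell^{-6}\min(Y_t,1)$.
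\end{lemma}

\begin{lemma}\label{lem:occ}
For $1\le\xi\le L^{2/3}$,
\[
\ev\int_0^\tau\ind\{0<Y_t\le\xi\}\,dt\le C\ell^6\xi.
\]
\end{lemma}

\begin{proof}
For $\zeta>0$ define the nonincreasing function
\[
\kappa(\zeta)=\ell^6\Bigl(1+\frac1\zeta\Bigr)\ind\{\zeta\le5\xi\}+\frac{L^3}\zeta\,\ind\{\zeta\le5L^{-3}\},
\]
and let $f(Y)=\int_0^\infty\min(Y,\zeta)\kappa(\zeta)\,d\zeta$. Then $f\ge0$, $f''=-\kappa$ and $f(1)\le C\ell^6\xi$.

An upward jump of $Y$ comes from an edge $(a,x)$ with $a\in\CT_t$, so its size is at most $q(x)\le4u(x)\le4Y$. By Taylor's formula, the drift of $f(Y_t)$ is at most $-\frac12\kappa(5Y_t)v_t$. This is never positive. By Lemma \ref{lem:var}, it is at most $-c$ when $0<Y_t\le\xi$. Optional stopping gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Let $p(t)=\prob(Y_t>0,\ t<\tau)$. We first show that
\begin{equation}\label{eq:p}
c\ell^{-9}t^{-1/2}\le p(t)\le C\ell^6t^{-1/2},\qquad1\le t<2L.
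\end{equation}
On the event defining $p(t)$, either $Y$ exceeds $\sqrt t$ before $\tau$, or it spends time $t$ in $(0,\sqrt t\,]$. The first event has probability at most $t^{-1/2}$, since $Y$ is a nonnegative martingale. The second has probability at most $C\ell^6t^{-1/2}$, by Lemma \ref{lem:occ}. This gives the upper bound.

Since $v=0$ when $Y=0$, Lemma \ref{lem:var} now gives
\[
\ev\,Y_{t\wedge\tau}^2\le1+C\ell^3\int_0^tp(t')\,dt'\le C\ell^9\sqrt t.
\]
As $\ev\,Y_{t\wedge\tau}=1$, Cauchy-Schwarz gives $\prob(Y_{t\wedge\tau}>0)\ge c\ell^{-9}t^{-1/2}$. The lower bound follows, because $\prob(\tau\le t)\le L^{-20}$.

\emph{Height.} Let $t<\tau$. By \eqref{eq:flat}, $Y_t>0$ implies $\hgt(\CT)\ge t-\ell-1$, and $Y_t=0$ implies $\hgt(\CT)\le t+\ell$. So \eqref{eq:p} yields
\begin{equation}\label{eq:height}
c\ell^{-10}k^{-1/2}\le\prob\bigl(\hgt(\CT)\ge k\bigr)\le C\ell^6k^{-1/2},\qquad1\le k\le L.
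\end{equation}
The upper bound here is trivial for $k\le3\ell$. This proves \eqref{eq:t1}.

\emph{Size, upper bound.} The $L$ trees of the bottom row are disjoint and identically distributed. So the expected number of sites of $\CT$ with $1\le y\le k$ is at most $k$. By Markov's inequality,
\begin{equation}\label{eq:mass}
\prob\bigl(|\CT|\ge n,\ \hgt(\CT)\le k\bigr)\le\frac k{n-1}\le\frac{2k}n.
\end{equation}
Take $k=n^{2/3}$ and use \eqref{eq:height}. This gives $\prob(|\CT|\ge n)\le C\ell^6n^{-1/3}$.

\emph{Size, lower bound.} Put $t=\ell^{40}n^{2/3}$ and $\xi=\ell^{-16}\sqrt t$. For large $L$ we have $t\le L$ and $1\le\xi\le L^{2/3}$. By Lemma \ref{lem:occ}, the probability that $Y$ spends time at least $t/2$ in $(0,\xi]$ before $\tau$ is at most $C\ell^{-10}t^{-1/2}\le p(t)/3$. Hence, with probability at least $2p(t)/3$, we have $t<\tau$ and $\int_0^tY_{t'}\,dt'\ge\xi t/2$.

By \eqref{eq:qcyl}, before $\tau$ the edges leaving the tree fire at total rate
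\[
\sum_{a\in\CT}\frac1{q(x)}\ge\sum_{a\in\CT}\frac{u(x)}{4u(x)^2}\ge\frac{cY}\ell,
\]
where the sums run over boundary edges $(a,x)$. On the event above, the integrated rate is therefore at least $c\xi t/\ell\ge\ell^2n$. The number of firings is a unit Poisson process evaluated at the integrated rate. So the probability that this rate reaches $\ell^2n$ with fewer than $n$ firings is at most $e^{-\ell}\le L^{-20}$. We conclude that
\begin{equation}\label{eq:sizelow}
\prob(|\CT|\ge n)\ge p(t)/2\ge c\ell^{-29}n^{-1/3},
\end{equation}
which completes the proof of \eqref{eq:t2}.

Finally, apply \eqref{eq:mass} with $k=\ell^{-30}n^{2/3}$ and \eqref{eq:height} with $k=\ell^{72}n^{2/3}$. Both probabilities are at most $C\ell^{-30}n^{-1/3}$. Dividing by \eqref{eq:sizelow} gives \eqref{eq:t3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A. Asselah and A. Gaudilli\`ere. From logarithmic to subdiffusive polynomial fluctuations for internal DLA and related growth models. \emph{Ann. Probab.} 41, 2013.

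\bibitem{BP} N. Berger and E. B. Procaccia. Logarithmic fluctuations of stationary Hastings-Levitov. arXiv:2502.03554.

\bibitem{BPT} N. Berger, E. B. Procaccia and A. Turner. Growth of stationary Hastings-Levitov. \emph{Ann. Appl. Probab.} 32, 2022. arXiv:2008.05792.

\bibitem{CLPZ} G. Chen, X. Li, E. B. Procaccia and Y. Zong. A Brownian web invariance principle: localized disturbance flows and Hastings-Levitov$(0)$. arXiv:2611.22175.

\bibitem{DJ} A. Dembo and M. Junge. Diffusion-limited aggregation: boundary, vacancies, and shape exclusion. arXiv:2610.37625.

\bibitem{Fre} D. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.

\bibitem{HL} M. B. Hastings and L. S. Levitov. Laplacian growth as one-dimensional turbulence. \emph{Physica D} 116, 1998.

\bibitem{HMP} H. Hedenmalm, P. Mozolyako and D. Panov. Discrete Gaussian free field via Hadamard's formula. arXiv:2603.14776.

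\bibitem{HN} H. Hedenmalm and P. J. Nieminen. The Gaussian free field and Hadamard's variational formula. arXiv:1201.0377.

\bibitem{JLS} D. Jerison, L. Levine and S. Sheffield. Logarithmic fluctuations for internal DLA. \emph{J. Amer. Math. Soc.} 25, 2012.

\bibitem{JLS2} D. Jerison, L. Levine and S. Sheffield. Internal DLA in higher dimensions. \emph{Electron. J. Probab.} 18, 2013.

\bibitem{KesFPP} H. Kesten. Aspects of first passage percolation. \emph{Lecture Notes in Math.} 1180, Springer, 1986.

\bibitem{KesHit} H. Kesten. Hitting probabilities of random walks on $\BZ^d$. \emph{Stochastic Process. Appl.} 25, 1987.

\bibitem{KesArms} H. Kesten. How long are the arms in DLA? \emph{J. Phys. A} 20, 1987.

\bibitem{LBG} G. F. Lawler, M. Bramson and D. Griffeath. Internal diffusion limited aggregation. \emph{Ann. Probab.} 20, 1992.

\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

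\bibitem{LS} I. Losev and S. Smirnov. How long are the arms in DBM? arXiv:2307.14931.

\bibitem{Mea} P. Meakin. Diffusion-controlled deposition on fibers and surfaces. \emph{Phys. Rev. A} 27, 1983.

\bibitem{NPW} L. Niemeyer, L. Pietronero and H. J. Wiesmann. Fractal dimension of dielectric breakdown. \emph{Phys. Rev. Lett.} 52, 1984.

\bibitem{NT} J. Norris and A. Turner. Hastings-Levitov aggregation in the small-particle limit. \emph{Comm. Math. Phys.} 316, 2012.

\bibitem{SS} O. Schramm and S. Sheffield. Harmonic explorer and its convergence to SLE$_4$. \emph{Ann. Probab.} 33, 2005.

\bibitem{Sil} V. Silvestri. Fluctuation results for Hastings-Levitov planar growth. \emph{Probab. Theory Related Fields} 167, 2017.

\end{thebibliography}

\section*{Appendices}
\appendix

\section{Proof of Lemma \ref{lem:std}}\label{app:std}

(i) The asymptotics of $\varphi$, and hence the bound on $G_A$, are \cite[Theorems 4.3.1 and 4.4.4]{LL}. The variational formula for the capacity, tested on the uniform measure, gives
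\[
1/\capa(A)\le C|A|^{-2}\sum_{a,a'\in A}(1+|a-a'|)^{2-d}\le C|A|^{2/d-1}.
\]
For $d=2$, $g_0(z,z)$ is the effective resistance from $z$ to the seed. It equals $2\varphi(z)$ on $\BZ^2$, and is at most $C(\log L+y(z)/L)$ on the cylinder.

(ii) This is Kesten's discrete Beurling estimate \cite{KesHit}; see also \cite[Section 6.8]{LL}.

(iii) Harnack's inequality \cite[Section 6.3]{LL} gives $f\ge cf(w)$ on $B(w,m/2)$. It remains to see that the walk from any site of the ball reaches $B(w,m/2)$ before leaving the ball with probability at least $c/m$. For sites at distance at least $C$ from the sphere, this follows from (i) by optional stopping for $\varphi(\cdot-w)$. From any other site, a bounded number of inward steps leads to such a site or to $w$.

(iv) We may assume that $m$ is large. By Harnack's inequality, the values of $f$ on $\{1.5m\le|z|\le3.5m\}$ are comparable. Since $f$ is regular off $B(2m)$, the number $f(\infty)$ is an average of some of these values. So $f\le Cf(\infty)$ on this annulus. By the gradient estimate for harmonic functions, $|\nabla f|\le Cf(\infty)/m$ on a slightly smaller one.

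Let $\chi$ vanish on $B(2m)$ and equal $1$ outside $B(3m)$, with $|\nabla\chi|\le C/m$ and $|\Delta\chi|\le C/m^2$. Then $\nu=\Delta(\chi f)$ is supported in $B(3m+1)$, has total mass zero, and satisfies $|\nu|\le Cf(\infty)m^{-2}$. For $|z|\ge4m$,
\[
|f(z)-f(\infty)|=\Bigl|\sum_w\nu(w)\bigl(\varphi(z-w)-\varphi(z)\bigr)\Bigr|\le Cf(\infty)\,m^{d-2}\cdot m|z|^{1-d}.\qed
\]

\section{Proof of Lemma \ref{lem:var}}\label{app:var}

We drop the subscript $t$. By \eqref{eq:flat}, all boundary edges lie in the \emph{layer} $\{|y-t|\le\ell+1\}$. The layer has at most $C\ell L$ sites, and $u\le C\ell$ on it by \eqref{eq:ubound}. Call a boundary edge $(a,x)$ \emph{red} if $a\in\CT$, and \emph{blue} otherwise. Thus $Y$ is the sum of $u(x)$ over red edges.

\subsection*{Geometry of the boundary}
Both $A$ and its complement are connected, so the duals of the boundary edges form a simple cycle around the cylinder. This orders $\partial A$ cyclically. Both $\CT$ and $A\setminus\CT$ are connected, so by planarity the red edges form an arc.

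Let $e_j$ be the edge going up from the highest occupied site of column $j$. Call the sites above that site the $j$-th \emph{ray}. The rays are disjoint, so the edges $e_j$ occur in cyclic order. Give \emph{index} $j$ to the edges from $e_j$ up to, but not including, $e_{j+1}$.

Let $\Gamma_j$ be the part of the rays $j$ and $j+1$ inside the layer, so that $|\Gamma_j|\le C\ell$. Let $\Pi_j$ be the set of vacant sites strictly between these two rays. These sites lie on no ray, so $\Pi_j$ is contained in the layer. A boundary edge of index $j$ ends in $\Pi_j\cup\Gamma_j$, and every boundary edge ending in $\Pi_j$ has index $j$. A path of vacant sites can enter or leave $\Pi_j$ only through $\Gamma_j$.

Sum $\Delta u=0$ over $\Pi_j$. This shows that the sum of $u(x)$ over boundary edges ending in $\Pi_j$ equals the flux into $\Pi_j$ from $\Gamma_j$. Therefore
\begin{equation}\label{eq:index}
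\sum_{(a,x)\text{ of index }j}u(x)\le C\ell|\Gamma_j|\le C\ell^2.
\end{equation}

\subsection*{The upper bound}
If all edges have the same color, then $v=0$. Otherwise let $D_j$ be the cyclic distance from $j$ to the nearer of the two indices at which the color changes.

For an edge $(a,x)$ of index $j$, the number $|\ind_\CT(a)-h(x)|$ is the probability that the walk from $x$ enters $A$ through an edge of the other color. If $D_j\ge3$, such a walk visits $\Gamma_j$ and later $\Gamma_{j'}$, for some $j'$ at distance at least $D_j$ from $j$. In between, it moves a horizontal distance at least $D_j-1$ without hitting a full row that lies at most $C\ell$ below its starting point. By the gambler's ruin estimate, this has probability at most $C\ell/D_j$. Together with \eqref{eq:index} and $q\le4u$, this gives
\[
v\le C\ell^2\sum_j\min(1,\ell/D_j)^2\le C\ell^3.
\]

\subsection*{The lower bounds}
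Assume $0<Y\le L^{2/3}$. Let $w_j$ be the site of column $j$ at height $\lceil t+2\ell\rceil$. Let $a_j$ be a site of $A$ nearest to $w_j$, and let $x_j$ be a neighbor of $a_j$ strictly closer to $w_j$. Call the edges $(a_j,x_j)$ \emph{exposed}. Since $|a_j-w_j|\le C\ell$, Lemma \ref{lem:std}(iii) gives
\begin{equation}\label{eq:hopf}
f(x_j)\ge cf(w_j)/\ell\qquad\text{for every }f\ge0\text{ harmonic outside }A.
\end{equation}
By \eqref{eq:ubound}, $u(w_j)\ge\ell$, so $u(x_j)\ge c$. A path of vacant sites inside $B(w_j,C\ell)$ joins $x_j$ to $w_j$. Hence the index of $(a_j,x_j)$ is within $C\ell$ of $j$.

There are at least $cL/\ell$ distinct exposed edges. They cannot all be red, since then $Y\ge cL/\ell>L^{2/3}$. Two cases remain.

\smallskip
\emph{Case 1: exposed edges of both colors exist.} Choose adjacent columns $j,j'$ with $a_j\in\CT$ and $a_{j'}\notin\CT$. If $h(w_j)\le1/2$, then \eqref{eq:hopf} gives $1-h(x_j)\ge c/\ell$. Otherwise $h(w_{j'})\ge h(w_j)/4\ge1/8$, and \eqref{eq:hopf} gives $h(x_{j'})\ge c/\ell$. Either way $v\ge c\ell^{-2}$, which implies both lower bounds.

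\smallskip
\emph{Case 2: all exposed edges are blue.} Then the indices of the red arc lie in an interval $I$ of length at most $C\ell$. We first show that every red edge $(a,x)$ satisfies
\begin{equation}\label{eq:escape}
1-h(x)\ge\frac{c\,u(x)}{Y\log L}.
\end{equation}
Let $z$ be vacant with $y(z)\le4L$. Adding $z$ to $A$ would remove charge $q(z)h(z)$ from $\CT$, so $q(z)h(z)\le Y$. By \eqref{eq:du} and Lemma \ref{lem:std}(i), $u(z)h(z)\le U/2$, where $U=CY\log L$. We may assume $U>Y\ge u(x)$.

Run the walk from $x$ until it hits $A$ or reaches a site with $u\ge U$. One step from a vacant site multiplies $u$ by at most $4$. By optional stopping, the second outcome has probability at least $u(x)/(4U)$. By \eqref{eq:ubound}, the site reached has height at most $t+\ell+4U\le4L$, so $h\le1/2$ there. This proves \eqref{eq:escape}.

Suppose that $N$ red edges together carry at least half of $Y$. By \eqref{eq:escape} and H\"older's inequality,
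\begin{equation}\label{eq:N}
v\ge\frac{c}{(Y\log L)^2}\sum_{(a,x)\text{ red}}u(x)^3\ge\frac{cY}{(N\log L)^2}.
\end{equation}
We may always take $N\le C\ell L$, and this gives $v\ge L^{-3}Y$.

Now let $Y\ge L^{-3}$. Consider a red edge $(a,x)$ with $x$ at horizontal distance more than $C\ell\log L$ from $I$. Then $x\in\Pi_j$ for some $j\in I$. To reach $\Gamma_j$, the walk from $x$ must cover this distance inside the layer. It leaves the layer with probability at least $c$ during each horizontal displacement of length $\ell$. So $u(x)\le L^{-6}$, if $C$ is large.

All such edges together carry at most $C\ell L^{-5}\le Y/2$. The remaining red edges number at most $C\ell^2\log L$. With this value of $N$, \eqref{eq:N} gives $v\ge cY/(\ell^4\log^4L)\ge c\ell^{-6}Y$. \qed

\end{document}
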